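# A note on the Severi problem for rational surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the irreducible components of the Severi varieties of every genus on an arbitrary smooth rational surface with a ruling, for all line bundles whose anticanonical degree is large compared with their degree on the fibres. No generality is assumed of the surface. In large genus, the components correspond to certain covers of the surface. In any genus, they are indexed by components of a Hurwitz space. We also find a blow-up of the plane at eleven points, and an ample line bundle on it, whose powers have Severi varieties with exponentially many components.

## 1. Introduction

Severi varieties parametrize the integral nodal curves of a fixed geometric genus in a linear system, and the Severi problem asks for their irreducible components. Harris [Ha] proved that for the plane there is only one. The same holds for Hirzebruch surfaces [Ty], for many toric surfaces with $h$-transverse polygons [CHT], and, with one exception, for rational curves on del Pezzo surfaces [Te]. For general blow-ups of the plane, [GLS] proves irreducibility under an upper bound on the number of nodes.

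In the other direction, Lang and Tyomkin [LT] showed that the covers of a singular toric surface defined by sublattices give rise to distinct components. They expect these to be all the components when the polarization is ample enough.

The aim of this note is to prove a classification of this kind on all rational surfaces with a ruling. Two difficulties arise that are absent from the toric case. The relevant covers need not be Galois, and the pieces of a degenerate curve may move in families of larger than expected dimension.

### 1.1. The main results

Let $X$ be a smooth complex projective surface, and $\pi\colon X\to\mathbb P^1$ a morphism whose general fibre $F$ is a smooth rational curve. Every rational surface other than $\mathbb P^2$ has such a ruling. Let $\Sigma\subset\mathbb P^1$ be the set of singular values of $\pi$. For a line bundle $L$, set
$$a:=L\cdot F,\qquad k:=-K_X\cdot L,$$
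and let $V_{g,L}\subset|L|$ be the locus of integral nodal curves of geometric genus $g$.

Call a connected finite cover $\beta\colon B\to\mathbb P^1$ *rigid* if it is unramified outside $\Sigma$. For any finite cover $\beta$, let $X_\beta$ be the minimal resolution of the normalization of $X\times_{\mathbb P^1}B$, and $\psi\colon X_\beta\to X$ the projection. An *admissible pair* $(\beta,M)$ consists of a rigid cover and a class $M\in \mathrm{NS}(X_\beta)$ such that:

- $\psi_*M=L$;
- $M\cdot\Gamma\geqslant0$ for every fibre component $\Gamma$ of $X_\beta\to B$, with equality unless $\psi$ is étale at the generic point of $\Gamma$.

We write $p_a(M)$ for the arithmetic genus of $M$.

**Theorem 1.** *For every $a\geqslant1$ there is a constant $g_*=g_*(X,\pi,a)$ with the following property. If $L\cdot F=a$ and $g\geqslant g_*$, then the irreducible components of $V_{g,L}$ are in bijection with the isomorphism classes of admissible pairs $(\beta,M)$ such that $p_a(M)\geqslant g$.*

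To include the remaining genera we need a finer invariant. Write $m_\Gamma$ for the multiplicity of a fibre component $\Gamma\subset X$, and assume that $L\cdot\Gamma\geqslant0$ for all $\Gamma$. Otherwise $V_{g,L}$ is empty.

A *labelled cover* is a connected cover $\varphi\colon C\to\mathbb P^1$ of degree $a$, simply branched outside $\Sigma$, with a *label* at each point $p\in\varphi^{-1}(\Sigma)$. A label is a component of the fibre of $X_\varphi$ over $p$ that maps onto a curve $\Gamma$ whose multiplicity $m_\Gamma$ equals the ramification index at $p$. Each $\Gamma$ over $\Sigma$ must occur exactly $L\cdot\Gamma$ times. Labelled covers of genus $g$ form a Hurwitz space $\mathcal H_{g,L}$. It is finite and étale over the space of configurations of
$$b:=2g-2+2a-\sum_\Gamma(m_\Gamma-1)\,L\cdot\Gamma$$
points in $\mathbb P^1\setminus\Sigma$.

For $k\geqslant5$, projecting a general curve to $\mathbb P^1$ defines a map of sets of components
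$$\eta\colon\pi_0(V_{g,L})\to\pi_0(\mathcal H_{g,L}).$$
Each component $H$ of $\mathcal H_{g,L}$ determines an admissible pair $(\beta_H,M_H)$; see §4.1.

**Theorem 2.** *For every $a\geqslant1$ there is a constant $k_*=k_*(X,\pi,a)$ such that, if $k\geqslant k_*$, then $\eta$ is injective for every $g\geqslant0$. Its image consists of the components $H$ with $p_a(M_H)\geqslant g$.*

The main ingredient of both results is the following degeneration theorem.

**Theorem 3.** *For every $a\geqslant1$ there is a constant $g_0=g_0(X,\pi,a)$ such that, if $L\cdot F=a$ and $g>g_0$, then the closure of every component of $V_{g,L}$ contains a component of $V_{g-1,L}$.*

Finally, the number of components can be very large, even for high powers of an ample line bundle.

**Theorem 4.** *There are a blow-up $X$ of $\mathbb P^2$ at eleven distinct points, and an ample line bundle $L$ on $X$ with $k>0$, such that the following holds. For all $n,r\geqslant1$ and all $1\leqslant g\leqslant1+\binom r2nk$, the variety $V_{g,nrL}$ has at least $\binom{2n}{n}^5/(10n)$ irreducible components.*

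### 1.2. Discussion

Suppose that all fibres of $\pi$ are reduced. Then labelled covers are simple covers, and these form a connected family by the theorem of Clebsch and Hurwitz. Moving a branch point around a point of $\Sigma$ changes the labelling there by a transposition, so $\mathcal H_{g,L}$ is connected as well. Theorem 2 then says that $V_{g,L}$ is irreducible for all $0\leqslant g\leqslant p_a(L)$ once $k\geqslant k_*$.

Reducibility already occurs for $K_X^2=0$. Let $X$ be the minimal resolution of the quotient of (elliptic curve)$\,\times\,\mathbb P^1$ by $(z,w)\mapsto(-z,-w)$. It is a rational elliptic surface, so $-K_X$ is nef, and its ruling has four singular fibres $A_i+2E_i+A_i'$. Take $L\cdot A_i=L\cdot A_i'=1$, $L\cdot E_i=2$ and $k\gg0$, so that $L$ is ample and $a=6$. In an admissible pair with $1<\deg\beta<6$, the cover $\beta$ must be one of the four triple covers simply branched over $\Sigma$, and $M$ is determined by $\beta$. Hence $V_{g,L}$ has exactly five components for $g_*\leqslant g\leqslant p_a(M)$, and is irreducible for $p_a(M)<g\leqslant p_a(L)$. Here $p_a(M)=p_a(L)/5+O(1)$.

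The constants in Theorems 1–3 depend on $a$, and we do not estimate them. These theorems therefore do not settle the Severi problem for all high powers of an ample line bundle. For such powers we obtain only Proposition 3.1 and Theorem 4.

### 1.3. The idea of the proofs

We follow the plan of Severi and Harris: degenerate to smaller genus, and then study the monodromy on the nodes. The use of covers to distinguish components comes from [LT], and in the case of K3 surfaces from [De]. In small genus we regard a curve as a section of a base change of $X$, as in [GHS], and the problem becomes linear. The stabilization of Hurwitz spaces in §4.2 is an elementary case of the argument of Conway and Parker; see [FV].

To lower the genus, we force the curve to contain a fibre and use the dimension count of Caporaso and Harris [CH]. On an arbitrary surface this count fails, because superabundant curves may split off together with the fibre. The new step is Proposition 5.2. It says that two disjoint degenerations attached to a component of large degree cannot occur together in codimension one. We prove it by using Kawamata–Viehweg vanishing to construct a tangent vector that opens one degeneration and preserves the other.

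## 2. Preliminaries, notation, and conventions

We work over $\mathbb C$. A curve is *vertical* if it lies in a fibre of $\pi$, and *horizontal* otherwise. The *ramification* of a non-constant map from a smooth curve to $X$ is the number of zeros of its differential. We recall some standard facts; see [CH, §2], [DS] and [Ty].

**Lemma 2.1.**

1. *Let $Z\subset|L|$ be an irreducible family of integral curves of geometric genus $g$, and $R$ the ramification of the normalization map of its general member. Then $\dim Z\leqslant g+\max(0,k-R-1)$. If the members have $r$ branches of total contact order $s$ with a fixed smooth curve, then the same bound holds with $s-r$ in place of $R$.*
2. *If $k\geqslant4$, then $V_{g,L}$ is smooth of pure dimension $k+g-1$, and is dense in the locus of integral curves of geometric genus $g$. A general member of any component is transverse to a given reduced curve and avoids a given finite set.*
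3. *If $k\geqslant4$, the nodes of a member of $V_{g,L}$ can be smoothed independently. The branches of $\overline V_{g+j,L}$ at this member correspond to the sets of $j$ nodes.*

Suppose that $k\geqslant5$, and let $f\colon C\to X$ be the normalization of a general member of a component of $V_{g,L}$. The tangent space to $V_{g,L}$ is $H^0(N_f)$, and $\deg N_f=2g-2+k$. So this space surjects onto the restriction of $N_f$ to any subscheme of length four. It follows that $\varphi:=\pi\circ f$ is simply branched outside $\Sigma$, and that the nodes lie on distinct smooth fibres over which $\varphi$ is unramified. Indeed, any coincidence that held along the whole component would impose a linear relation on such a restriction.

The map $f$ defines a section of $X_\varphi$. By Lemma 2.1(2), the fibre components met by this section are labels. This defines $\eta$.

We will also use the following local observation. Let $\Gamma^\circ$ be the complement in $\Gamma$ of the other components of its fibre. Near a point of $\Gamma^\circ$, the ruling is given by $x^{m_\Gamma}$ times a unit. Hence a normalized base change whose index divides $m_\Gamma$ is étale over $X$ along $\Gamma^\circ$.

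## 3. The case of small genus

**Proposition 3.1.** *There is a constant $c_X$, depending only on $(X,\pi)$, such that $\eta$ is bijective whenever $k\geqslant c_Xa+4g$.*

*Proof.* The kernel of $d\pi$ is the line bundle $T_\pi=-K_X-2F+\sum(m_\Gamma-1)\Gamma$. Set $v:=T_\pi\cdot L$. Then $v\geqslant k-2a$, and
$$b+(v+1-g)=k+g-1.\tag{3.1}$$

Fix a labelled cover $\varphi\colon C\to\mathbb P^1$. Each label has multiplicity one in its fibre, so we can contract all other components of that fibre. This gives a $\mathbb P^1$-bundle $P=\mathbb P(\mathcal E)$ over $C$.

The maps $f\colon C\to X$ that are transverse to the reduced singular fibres and induce the given labelled cover are the sections of $P$ avoiding a certain finite set. The normal bundle of such a section is $f^*T_\pi$. The class $f_*C$ has the same degree as $L$ on every fibre component, so it equals $L+jF$ for an integer $j$, and the section has self-intersection $v+2j$. In particular, $v\equiv\deg\mathcal E \pmod 2$, and the maps of class $L$ correspond to the sections of self-intersection $v$.

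Fix three distinct sections of $\pi$, and let $\sigma_1,\sigma_2,\sigma_3$ be the induced sections of $P$. Over a point of $\varphi^{-1}(\Sigma)$, their local intersection numbers depend only on the label, and there are finitely many types of labels. Elsewhere, they are the local intersection numbers in $X$ multiplied by the ramification index. Since
$$\sigma_1^2=\sigma_1\sigma_2+\sigma_1\sigma_3-\sigma_2\sigma_3,$$
we get $|\sigma_1^2|\leqslant ca$, with $c$ depending only on $(X,\pi)$.

Sections of self-intersection $v$ are given by nowhere vanishing elements of $H^0(\mathcal E\otimes\Lambda)$, where $\Lambda$ is a line bundle with $\deg(\mathcal E\otimes\Lambda)=v$. The section $\sigma_1$ exhibits $\mathcal E\otimes\Lambda$ as an extension of line bundles of degrees $(v\pm\sigma_1^2)/2$. Thus, for a suitable $c_X\geqslant 5$,
$$H^1\big(\mathcal E\otimes\Lambda(-D)\big)=0\quad\text{for all effective $D$ with }\deg D\leqslant\max(a,12).\tag{3.2}$$
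Therefore the maps of class $L$ inducing our labelled cover form a dense open subset of a projective bundle over a component of $\operatorname{Pic}(C)$. This set is irreducible of dimension $v+1-g$. By (3.2), its general member separates the points of a general fibre of $\varphi$, and so is birational onto its image.

Now let the labelled cover vary. Every component of the resulting space of maps has dimension at least $k+g-1$, so by (3.1) it dominates a component of $\mathcal H_{g,L}$. The fibres are non-empty and irreducible, so the two spaces have the same set of components. We conclude by Lemma 2.1(2). ∎

## 4. The invariants

### 4.1. The admissible pair of a component

Let $\varphi\colon C\to\mathbb P^1$ be a labelled cover in a component $H$. Let $G$ be its monodromy group, and $G_0$ the normal subgroup generated by the transpositions at the branch points outside $\Sigma$. Then $G_0$ is the product of the symmetric groups of its orbits. These orbits define a factorization
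$$C\longrightarrow B\xrightarrow{\ \beta_H\ }\mathbb P^1,$$
and $\beta_H$ is the largest rigid cover through which $\varphi$ factors. We call it the *rigid quotient*. Set $d:=\deg(C\to B)$. If $b>0$, then $d\geqslant2$, and $G$ is transitive on the pairs of distinct sheets lying in one orbit of $G_0$. So the curve of pairs of distinct points in the fibres of $C\to B$ is irreducible.

The space $\mathcal H_{g,L}$ does not change when $L$ is replaced by $L+jF$. For $j\gg0$, Proposition 3.1 gives a map $C\to X$ of class $L+jF$ inducing $\varphi$. By the observation at the end of §2, it lifts to the étale locus of $X_{\beta_H}\to X$. Let $M_H$ be the class of the lift minus $j$ fibres.

A class on $X_\beta$ is determined by its push-forward and its degrees on the fibre components. Hence $M_H$ is independent of $j$, and a general curve in any component $V$ with $\eta(V)=H$ lifts to a curve of class $M_H$. The pair $(\beta_H,M_H)$ is admissible, and up to isomorphism it depends only on $H$.

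Let $F'$ denote a fibre of $X_\beta\to B$. For fixed $a$, there are finitely many admissible pairs up to adding multiples of $F'$ to $M$ and of $F$ to $L$. Moreover,
$$p_a(M+jF')=p_a(M)+j(d-1),\qquad d=M\cdot F'=a/\deg\beta.\tag{4.1}$$

### 4.2. Stabilization and internal nodes

Suppose that $b>0$. Insert two new branch points in a small disc, both with the same transposition from $G_0$. The choice involved is a general point of the irreducible curve of pairs above. So we obtain a well-defined map
$$\operatorname{st}\colon\pi_0(\mathcal H_{g,L})\to\pi_0(\mathcal H_{g+1,L}),$$
and this map preserves the admissible pair.

**Lemma 4.1.** *The map $\operatorname{st}$ is bijective for all $g$ larger than a constant depending only on $(X,\pi,a)$.*

*Proof.* If a cover has more than $2\binom a2$ branch points outside $\Sigma$, then three of them have the same transposition. Braid moves make these three adjacent without changing that transposition. Deleting two of them shows that the cover lies in the image of $\operatorname{st}$. A sequence of surjections of finite sets is eventually bijective. Finally, for fixed $a$ there are finitely many possibilities for the numbers $L\cdot\Gamma$. ∎

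Call a node of a general curve in a component $V$ *internal* if its two branches have the same image in $B$. The internal nodes are the nodes of the lift to $X_{\beta_H}$, where $H=\eta(V)$, so there are $p_a(M_H)-g$ of them. Smoothing any node creates two branch points, whose transposition exchanges the two sheets through that node. Thus smoothing an internal node replaces $H$ by $\operatorname{st}(H)$.

**Lemma 4.2.** *Suppose that $k\geqslant c_Xa+4g$, that $b>0$, and that there are at least six internal nodes. Then the monodromy of $V$ is transitive on the sets of internal nodes of any given cardinality.*

*Proof.* Fix a general labelled cover and a general $\Lambda$, as in the proof of Proposition 3.1. Consider six pairs $\{p_i,q_i\}$ in fibres of $C\to B$, lying over distinct unbranched points of $\mathbb P^1\setminus\Sigma$. Such ordered sextuples form an irreducible variety.

The condition $f(p_i)=f(q_i)$ is an irreducible quadratic equation on the values at $p_i,q_i$ of a section of $\mathcal E\otimes\Lambda$. By (3.2), evaluation at the twelve points is surjective. So the incidence variety of sections and sextuples is irreducible, and the monodromy is $6$-transitive on the internal nodes. A $6$-transitive permutation group contains the alternating group, by the classification of finite simple groups [Ca]. ∎

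## 5. Degeneration of curves

Fix $a\geqslant1$ and a component $V$ of $V_{g,L}$ with $k\geqslant 5$. Let $\mathcal V$ be the closure, in the stack of stable maps, of the locus of normalizations of members of $V$. The *defect* of an irreducible family $Z\subset\mathcal V$ is $\dim V$ minus the dimension of the image of $Z$ in $|L|$. A quantity is *bounded* if it is bounded in terms of $X,\pi,a$ and the defect, independently of $L$ and $g$.

We measure degrees with an ample $\mathbb Q$-divisor $h$ such that $h\cdot F=2$. The class $K_X+h$ is orthogonal to $F$, so it is a combination of fibre components. Hence there is a constant $c_0$ such that
$$|(K_X+h)\cdot\Gamma|\leqslant c_0\,F\cdot\Gamma\quad\text{for every horizontal integral curve }\Gamma.\tag{5.1}$$

### 5.1. Families of bounded defect

**Lemma 5.1.** *Let $f\colon C\to X$ be a general member of an irreducible family $Z\subset\mathcal V$.*

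1. *The number of components of $C$, the number of nodes, and the degree of the vertical part of $f_*C$ are bounded.*
2. *A component of sufficiently large degree maps birationally onto a horizontal curve $\Gamma$ of multiplicity one in $f_*C$. With the rest of the cycle fixed, $\Gamma$ moves in a family of dimension at least $h\cdot\Gamma$ minus a bounded number.*
3. *Let $g_v$ and $R_v$ be the geometric genera and ramifications of the non-contracted components. Then $\rho:=2g-2+\sum_v(2-2g_v+R_v)$ is bounded.*

*Proof.* Let $c$ be the defect. Write $f_*C=\sum n_i\Gamma_i+W$, where $W$ is vertical and the $\Gamma_i$ are distinct horizontal curves of geometric genera $\gamma_i$.

By Lemma 2.1(1) and (5.1), the curve $\Gamma_i$ moves in dimension at most $\gamma_i+h\cdot\Gamma_i+c_0F\cdot\Gamma_i$. The cycle $W$ moves in dimension at most $\frac12h\cdot W$. The whole cycle moves in dimension at least $h\cdot L-c_0a+g-1-c$. Therefore
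$$\tfrac12h\cdot W+\sum(n_i-1)\,h\cdot\Gamma_i+\Big(g-\sum\gamma_i\Big)\leqslant c+1+2c_0a.$$
All three terms are non-negative. This bounds the vertical degree, the number of non-contracted components, the total genus of the contracted components, and the first Betti number of the dual graph. Stability now gives (1).

The inequality also shows that a curve $\Gamma_i$ of large degree has $n_i=1$. Subtracting the upper bounds for the other curves, we see that $\Gamma_i$ moves, with the rest fixed, in dimension at least $\gamma_i+h\cdot\Gamma_i$ minus a bounded number. This gives (2). By Lemma 2.1(1), it also bounds the ramification of the components of large degree.

The remaining components have bounded degree and bounded genus, hence bounded ramification. Since $g-\sum g_v$ is bounded, (3) follows. ∎

### 5.2. Disjoint degenerations are independent

Fix a smooth fibre $F_t$, and mark the $a$ points in which a general member of $V$ meets it. Choose a component of the resulting cover of $V$. Let $\mathcal V_t$ be the normalization of its closure in the stack of $a$-pointed stable maps. It surjects onto $\mathcal V$, and we define the defect of a family in $\mathcal V_t$ as before.

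**Proposition 5.2.** *Let $f\colon C\to X$ be a general member of a prime divisor $\mathcal D\subset\mathcal V_t$. Let $C_1\subset C$ be a component whose degree exceeds a suitable bounded number. Then the union of the nodes of $C$ and the components other than $C_1$ is connected or empty.*

*Proof.* Suppose that this union is the disjoint union of two non-empty closed sets $\Xi'$ and $\Xi''$. Each of them contains a node.

*Step 1: a one-parameter family.* Choose a curve in $\mathcal V_t$ through $[f]$ whose general point is a general point of $\mathcal V_t$. Let $\mathcal O$ be the local ring of its normalization at a point over $[f]$, with uniformizer $u$. The generic map is an immersion, so it lifts to $\mathbb P(T_X)$.

After a base change, take the pointed stable model of this lift, and let $Y\to\operatorname{Spec}\mathcal O$ be its minimal resolution. We may assume that the components $C_v$ of the special fibre are smooth. We still write $f$ for the map $Y\to X$, and $C_1$ for the component over $C_1$. Let $\sigma$ be the sum of the marked sections, and $\omega$ the relative dualizing sheaf. Then $\omega^{-1}$ is the sheaf of vector fields tangent to the fibres.

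The lift defines a line subbundle $\mathcal T\subset f^*T_X$. The differential identifies $\omega^{-1}$ with $\mathcal T(-\Psi)$, where $\Psi$ is an effective divisor supported on the components contracted by $f$. Consider the line bundle
$$\mathcal N:=f^*T_X(-\Psi-\sigma)\big/\omega^{-1}(-\sigma)\ \cong\ \omega(Q),\qquad Q:=-f^*K_X-2\Psi-\sigma .$$

*Step 2: a vanishing statement.* On a non-contracted component, $\deg\mathcal T=2-2g_v+R_v$ and $\Psi\cdot C_v\geqslant0$. On a contracted component, $\deg\mathcal T=-d_v\leqslant0$. The total degree of $\mathcal T$ is $2-2g$, so $\sum d_v=\rho$.

On a contracted component we have $\Psi\cdot C_v=\omega\cdot C_v-d_v$. This is at least $-d_v$ unless $C_v$ is a rational tail, in which case it equals $-d_v-1$. By stability, such a tail has $d_v>0$ or carries a marked point. Since $\sum_v\Psi\cdot C_v=0$, we obtain
$$\sum_v|\Psi\cdot C_v|\leqslant4\rho+2a.$$
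By Lemma 5.1 and (5.1), the sum $\sum_v\min(0,Q\cdot C_v)$ is therefore bounded, and $Q\cdot C_1$ differs from the degree of $C_1$ by a bounded amount.

The intersection form on the components $C_v\ne C_1$ is negative definite. So there is a $\mathbb Q$-divisor $\Phi$ supported on them such that
$$\Phi\cdot C_v=\min(0,Q\cdot C_v)\quad\text{for all }v\ne1.$$
It is effective because these numbers are non-positive, and $\Phi\cdot C_1=-\sum_{v\neq1}\Phi\cdot C_v$ is bounded. If the degree of $C_1$ is large, then $Q-\Phi$ is relatively nef and big. The relative Kawamata–Viehweg theorem [KM, §2.5] gives
$$H^1(Y,\mathcal N')=0,\qquad\text{where }\mathcal N':=\mathcal N(-\lfloor\Phi\rfloor)\subset\mathcal N.\tag{5.2}$$

*Step 3: gluing two deformations.* Let $\Theta\subset Y$ be the union of the marked sections and the components $C_v\ne C_1$. Write $\Theta=\Theta'\sqcup\Theta''$, where the closed sets $\Theta'$ and $\Theta''$ contain the preimages of $\Xi'$ and $\Xi''$, respectively.

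On $Y\setminus\Theta$ the map $f$ is a fibrewise immersion with normal bundle $\mathcal N'$. Its deformations over $\mathcal O[\varepsilon]$, where $\varepsilon^2=0$, are classified there by sections of $\mathcal N'$, up to unique isomorphism.

Over any open subset of $Y$, we can add a section $\nu$ of $\mathcal N$ to a deformation. Choose local lifts $\xi_i$ of $\nu$ to $f^*T_X(-\Psi-\sigma)$. Their differences come from vector fields in $\omega^{-1}(-\sigma)$. Reglue the curve by these vector fields, and change the map by $\varepsilon\xi_i$. This operation changes neither the local structure of the deformed curve nor the images of the marked points.

Let $D_0$ be the trivial deformation of $(Y,\sigma,f)$, and $D_1$ the deformation induced by $u\mapsto u+\varepsilon$. On $Y\setminus\Theta$, the latter is given by a section $\nu_1$ of $\mathcal N'$. By (5.2) and the Mayer–Vietoris sequence,
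$$\nu_1=\nu''-\nu',\qquad \nu'\in H^0(Y\setminus\Theta'',\mathcal N'),\quad \nu''\in H^0(Y\setminus\Theta',\mathcal N').$$
Thus $D_1+\nu'$ on $Y\setminus\Theta''$ and $D_0+\nu''$ on $Y\setminus\Theta'$ glue to a deformation of the pointed map. Its marked points still map to $F_t$.

After stabilization, this deformation defines a derivation $\theta$, with values in $\mathcal O$, of the local ring of a chart of the stack of pointed stable maps. At the generic point of $\operatorname{Spec}\mathcal O$ it is tangent to $\mathcal V_t$.

Let $\tau_e$ be the smoothing parameter of a node $e$ of $C$. Up to a unit, its pull-back is the product of the smoothing parameters along the corresponding chain of nodes in $Y$. In $\mathcal O[\varepsilon]$, it is therefore a unit times a positive power of $u+\varepsilon$ if $e\in\Xi'$, and a unit times a power of $u$ if $e\in\Xi''$. Hence
$$\theta(\tau_e)/\tau_e\notin\mathcal O\ \text{ for }e\in\Xi',\qquad \theta(\tau_e)/\tau_e\in\mathcal O\ \text{ for }e\in\Xi''.\tag{5.3}$$

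*Step 4: the contradiction.* At the general point $[f]$ of $\mathcal D$, both $\mathcal V_t$ and $\mathcal D$ are smooth, and $\mathcal D$ is unramified over the stack of stable maps. So there are local coordinates $s,x_1,x_2,\dots$ on $\mathcal V_t$ such that $\mathcal D=\{s=0\}$ and the $x_i$ are pulled back from the chart. In particular, $\theta(x_i)\in\mathcal O$.

Write $\tau_e=s^{\ell_e}w_e$, with $\ell_e>0$ and $w_e$ a unit. Then
$$\frac{\theta(\tau_e)}{\tau_e}\equiv\frac{\theta(s)}{s}\Big(\ell_e+s\,\frac{\partial_sw_e}{w_e}\Big)\pmod{\mathcal O},$$
and the expression in parentheses is a unit. So whether the left-hand side lies in $\mathcal O$ does not depend on $e$. This contradicts (5.3). ∎

### 5.3. Splitting off a fibre

**Lemma 5.3.** *If $k$ is large in terms of $(X,\pi,a)$, then $\overline V$ contains a cycle $\Gamma+jF_t$, where $\Gamma$ is integral, $F_t$ is a smooth fibre, and $j\geqslant1$.*

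*Proof.* We first find a smooth fibre $F_t$ and a family $Z\subset\mathcal V$ of bounded defect, whose general member has a component $C_1$ of large degree and satisfies:

$(*)$ the image contains $F_t$, and no non-contracted connected component of $f^{-1}(F_t)$ meets a horizontal component other than $C_1$.

We construct a sequence of families $Z^i$ of bounded defect, each with a distinguished component $C^i$ of large degree. We pass to finite covers when needed to name components and nodes. Start with $Z^0=\mathcal V$.

Given $Z^i$, let $\mu$ send a general member to the cycle $f_*C-f_*C^i$ together with the images of the nodes on $C^i$. Choose $t$ general. Then a general value of $\mu$ consists of a cycle not containing $F_t$ and of points outside $F_t$.

By Lemma 5.1, the curves $f(C^i)$ in a general fibre of $\mu$ form a family of large dimension. Containing $F_t$ imposes at most $a+1$ linear conditions on them. So the closure of this fibre contains stable maps in which the limit of $f(C^i)$ contains $F_t$. Letting the fibre vary, we obtain an irreducible family $Z^{i+1}$ of such maps. Its defect exceeds that of $Z^i$ by at most $a+1$ plus twice the number of nodes, so it is bounded.

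In a general member of $Z^{i+1}$, the limit of $C^i$ is joined to the rest of the curve at nodes that do not lie over $t$. It also contains all non-contracted components over $t$. If this limit has only one horizontal component, then $(*)$ holds. Otherwise, let $C^{i+1}$ be its horizontal component of largest degree.

The degree of $C^i$ over $\mathbb P^1$ decreases strictly, so the process stops after at most $a$ steps. The vertical parts have bounded degree, so the final component has degree at least $h\cdot L/a^a$ minus a bounded number. This gives $Z$.

On $\mathcal V_t$, the restriction to $F_t$ of the equation of the image curve is a multiple of the binary form vanishing at the images of the marked points. Locally, the factor of proportionality is a regular function $\lambda$. It vanishes exactly where the image contains $F_t$. Hence some prime divisor $\mathcal D\subset\{\lambda=0\}$ contains a family dominating $Z$, and $\mathcal D$ has bounded defect.

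A general member of $\mathcal D$ specializes to a general member of $Z$. So it satisfies $(*)$ with respect to the component $C_1'$ whose limit contains $C_1$. Let $T$ be a non-contracted connected component of its fibre over $t$. Then $T$ meets no component outside $T$ other than $C_1'$. By Proposition 5.2, the whole curve is $C_1'\cup T$. By Lemma 5.1(2), its image is a cycle of the required form. ∎

The next lemma is the dimension count of [CH].

**Lemma 5.4.** *If $k$ is large in terms of $(X,\pi,a)$, then $\mathcal V$ contains a stable map with domain $C_1\cup T$ of the following form. The curve $C_1$ is smooth, and maps birationally onto its image with bounded ramification. The curve $T$ is connected of arithmetic genus zero, and maps with degree one onto a smooth fibre.*

*Proof.* Consider the image of $\mathcal V_t$ in $|L|\times F_t^a$. In it, the locus $\{\lambda=0\}$ has pure dimension $k+g-2$. Choose a component through a point over the cycle of Lemma 5.3. Its general cycle has an integral horizontal part and contains no component of a singular fibre, since both conditions are open.

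Take a family of pointed stable maps dominating this component. It has defect at most $a+1$. Its general member has one horizontal component $C_1$, of geometric genus $\gamma$ and class $L-jF$, with $j$ bounded.

Let $T_1,\dots,T_m$ be the non-contracted connected components of $f^{-1}(F_t)$, so that $1\leqslant m\leqslant j$. Suppose that they meet $C_1$ in $r$ points, at which the total contact order of $C_1$ with $F_t$ is $s$. Then exactly $s$ marked points lie on the $T_i$. The other marked points map to the finite set $f(C_1)\cap F_t$. The image contains at most $j-m$ other fibres. By Lemma 2.1(1),
$$k+g-2\leqslant\big(k-2j+\gamma-1-(s-r)\big)+s+(j-m).$$
This rearranges to
$$j+(g-\gamma-r+m)\leqslant1.$$
The genus formula for a nodal curve gives $g-\gamma-r+m\geqslant\sum p_a(T_i)\geqslant0$. So $j=m=1$ and $g=\gamma+r-1$. It follows that $p_a(T_1)=0$ and that $C_1$ is smooth. Any other components form contracted rational tails, which disappear when we forget the markings. The ramification is bounded by Lemma 5.1. ∎

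### 5.4. Proof of Theorem 3

Curves of bounded degree have bounded genus. So we can choose $g_0$ such that $g>g_0$ forces $k$ to be as large as we need.

We first check that the nodes of a map $f\colon C_1\cup T\to X$ as in Lemma 5.4 can be smoothed independently, and that the stack is smooth at $[f]$. It suffices to show that $H^1(\omega_C^{-1})\to H^1(f^*T_X)$ is surjective. Dually, we must show that
$$H^0(f^*\Omega_X\otimes\omega_C)\to H^0(\omega_C^{2})$$
is injective.

On $C_1$, an element of the kernel is a section of a line bundle of degree $R+r-(k-2)<0$. Here $R$ is the ramification of $C_1$, and $r\leqslant a$ is the number of nodes on it. So the element vanishes on $C_1$, and is a section of $f^*\Omega_X\otimes\omega_T$. It is then zero, because $T$ has genus zero and $f^*T_X$ is globally generated on $T$. The same argument applies when $C_1$ is irreducible with one node.

We now prove the following by induction on $h\cdot L$: the stack $\mathcal V$ contains a divisor whose general member is a birational map from an irreducible curve with one node. By Lemma 2.1(2), the images of these maps are dense in a component of $V_{g-1,L}$, so this proves the theorem.

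Take the map of Lemma 5.4, and smooth all of its nodes except one node of $C_1\cap T$. If $r\geqslant2$, this node is non-separating, and we are done.

If $r=1$, we obtain a family of dimension $k+g-2$ of maps consisting of a curve of genus $g$ and class $L-F$, with a fibre attached at a point. By dimension, the curve is general in a component $V'$ of $V_{g,L-F}$, and the point is arbitrary. Apply the induction hypothesis to $V'$. It shows that $\mathcal V$ contains a general member of a one-nodal divisor for $V'$, with a general fibre attached. Smoothing the attaching node gives the required divisor. ∎

## 6. Proofs of the main results

### 6.1. Proof of Theorem 2

If $\eta(V)=H$, then a general curve of $V$ lifts to an integral curve of class $M_H$. So $p_a(M_H)\geqslant g$.

Choose $g_1\geqslant g_0+a$ such that $b>0$ and $\operatorname{st}$ is bijective in all genera $g\geqslant g_1$. Choose $k_*\geqslant c_Xa+4g_1$ such that, for $k\geqslant k_*$, every admissible pair with $d\geqslant2$ has $p_a(M)\geqslant g_1+6$. This is possible by (4.1). For $g\leqslant g_1$, the theorem follows from Proposition 3.1.

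Let $g>g_1$. Let $V$ be a component of $V_{g_1,L}$ such that $H=\eta(V)$ satisfies $p_a(M_H)\geqslant g$. By Lemma 4.2, smoothing $g-g_1$ internal nodes gives a component $V(g)$ of $V_{g,L}$ that does not depend on the choice of the nodes. Moreover,
$$\eta(V(g))=\operatorname{st}^{\,g-g_1}(\eta(V)).$$
The map $\operatorname{st}$ is bijective, and so is $\eta$ in genus $g_1$. It therefore remains to show that every component $W$ of $V_{g,L}$ is of the form $V(g)$.

By Theorem 3, the closure of $W$ contains a component of $V_{g_1-a,L}$. By Lemma 2.1(3), $W$ is obtained by smoothing a set $S$ of nodes of a general curve in that component, and $|S|>a$.

Suppose that we smooth a subset $S'\subseteq S$. The rigid quotient of the resulting curve is the largest rigid intermediate cover of the original curve that identifies the two branches of every node of $S'$. Adding a node whose branches are not yet identified lowers the degree of this quotient. So there is a subset $S'$ with $|S'|=a$ whose quotient identifies the branches of all nodes of $S$.

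Smoothing $S'$ gives a component $V$ of $V_{g_1,L}$, on which the nodes of $S\setminus S'$ are internal. Thus $W=V(g)$. ∎

### 6.2. Proof of Theorem 1

Choose $g_*\geqslant g_1$ larger than the genus of every rigid cover of degree $a$. Then an admissible pair with $p_a(M)\geqslant g_*$ has $d\geqslant2$. By (4.1), after increasing $g_*$, both sets in the theorem are empty unless $k\geqslant k_*$.

By Theorem 2, it now suffices to prove that, for $g\geqslant g_1$, the map $H\mapsto(\beta_H,M_H)$ is a bijection onto the isomorphism classes of admissible pairs with $d\geqslant2$. This statement does not depend on $g$, because $\operatorname{st}$ is bijective. It is also unchanged by adding fibres to $L$ and $M$. So we may assume that $k$ is as large as we wish.

Let $(\beta,M)$ be an admissible pair with $d\geqslant2$, and put $p:=p_a(M)$. For large $k$, the direct images on $B$ of the line bundles of class $M$ have no $H^1$. So the effective divisors of class $M$ form a projective bundle over the Jacobian of $B$, and in particular an irreducible family.

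*Injectivity.* Suppose that two components of $\mathcal H_{p,L}$ have the pair $(\beta,M)$. By Theorem 2, they come from components of $V_{p,L}$. The general curves of these components lift to smooth curves of class $M$. So each of the two components contains the push-forward of a dense open subset of the irreducible family above. Hence they coincide.

*Surjectivity.* A relatively nef line bundle on a ruled surface is relatively globally generated [Li, Theorem 12.1]. So, for large $k$, a line bundle of class $M$ is big and globally generated, and it separates points in distinct fibres. Its general member is smooth and connected. It lies in the étale locus of $\psi$, and maps birationally onto its image.

The deformations of this immersion lift to $X_\beta$, and define a component of $V_{p,L}$. Let $H$ be its image under $\eta$. Then $\beta_H$ dominates $\beta$, and $p_a(M_H)\geqslant p$. If $\deg\beta_H>\deg\beta$, this inequality contradicts (4.1) for large $k$. Hence $(\beta_H,M_H)=(\beta,M)$. ∎

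### 6.3. Proof of Theorem 4

Blow up six general points of the plane. Consider the ruling by the cubics that are singular at the first point and pass through the other five. It has five singular fibres, each the union of a line and a conic. Blow up their five nodes. We obtain a blow-up $X$ of the plane at eleven distinct points, with five singular fibres $A_i+2E_i+A_i'$.

We construct a rigid cover of genus one. On $\mathbb Z/5$, the involutions $x\mapsto c-x$ for $c=0,1,1,0$ generate a transitive group and have product one. Replace the last involution by its two transpositions. This gives a rational rigid cover of degree five, with ramification type $(2,2,1)$ over three points of $\Sigma$ and $(2,1,1,1)$ over the other two.

Take the double cover of its source branched at two of the unramified points in each of the last two fibres. The composition $B_1\to\mathbb P^1$ has degree ten and genus one. It has type $(2,2,2,2,1,1)$ over every point of $\Sigma$.

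Choose $L$ with $L\cdot A_i=L\cdot A_i'=1$ and $L\cdot E_i=4$. For example, label $B_1$ accordingly, and take the class of a general section of large self-intersection of the associated $\mathbb P^1$-bundle. After adding fibres, $L$ is ample and $k\geqslant10c_X+4$. Then Proposition 3.1 applies in genus one to every positive multiple of $L$.

Choose connected étale covers $C\to B\to B_1$ of degrees $r$ and $n$, and let $\beta\colon B\to\mathbb P^1$ be the projection. Over each point of $\Sigma$, label the ramified points of $B$ by the component over $E_i$. Label $n$ of the unramified points by $A_i$, and the other $n$ by $A_i'$. There are $\binom{2n}{n}^5$ such labellings $\ell$. Each pulls back to $C$, and Proposition 3.1 gives a curve $C_\ell\in V_{1,nrL}$ inducing this labelled cover.

The curve $C_\ell$ lifts to the $\mathbb P^1$-bundle over $B$ defined by $\ell$. The lift has degree $r$ over $B$ and anticanonical degree $nrk$. Since $B$ has genus one, its self-intersection is $nr^2k$, and its arithmetic genus is $1+\binom r2nk$. Thus it has $\binom r2nk$ nodes.

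Smoothing $g-1$ of these nodes gives a component $V_\ell$ of $V_{g,nrL}$. The normalization of a general member of $V_\ell$ has a map to $B$ over $\mathbb P^1$, under which its labelling is the pull-back of $\ell$. A connected cover of $\mathbb P^1$ has at most $\deg\beta=10n$ maps to $B$ over $\mathbb P^1$, and each such map determines at most one $\ell$. So at most $10n$ labellings give the same component. ∎
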